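# Splitting of Singular Fibers and the Slope of Fibered Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two theorems are proved. The first gives a numerical condition under which a singular fiber of a family of Riemann surfaces splits, whatever its complex structure. It settles the Morsification conjecture of Xiao and Reid in genus three. The second shows, in every genus, that a modular form of slope at least six vanishes at each singular fiber to at least the order predicted by that conjecture. This gives a nonnegative Horikawa index, and extends the slope inequalities coming from the moduli space of curves to fibrations with arbitrary singular fibers.

&nbsp;

A singular fiber in a family of Riemann surfaces can often be broken into simpler ones by perturbing the family. The Morsification conjecture, which goes back to Xiao and Reid [R], predicts that one can continue until only single nodes and multiples of smooth curves remain. Its main purpose concerns the invariants of fibered surfaces [AK]. An effective divisor on the moduli space gives a linear inequality between the Chern numbers of a surface with nodal fibers, and splitting would carry this inequality over to arbitrary fibers.

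We will obtain this conclusion without assuming the conjecture. A fiber that fails a certain numerical condition always splits. A fiber that satisfies the condition loses so many holomorphic differentials under stable reduction that it obeys the required inequality already. Together the two cases cover all divisors of slope at least six, which includes every effective divisor whose class we know. We do not settle the conjecture itself in genus greater than three.

The genus $g$ is always at least $2$. Disks are centered at the origin and will be shrunk without comment.

## 1. Atomic fibers

A *degenerating family* $(M,D,\varphi)$ is a proper holomorphic map from a nonsingular complex surface onto a disk, whose fibers over $D-\{0\}$ are smooth connected curves of genus $g$. We assume it *minimal*, that is, free of $(-1)$-curves. Write the central fiber as $F=\sum_{i=1}^n m_iC_i$, and put
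$$R=\sum C_i,\qquad k=\gcd(m_1,\dots,m_n),\qquad e(F)=\chi_{\rm top}(R)-(2-2g).$$
The number $e(F)$ is positive if $F$ is singular [BHPV, III.11]. A *Lefschetz fiber* is a reduced fiber whose only singularity is one node.

A *deformation* of the family is a proper flat holomorphic map $\Phi=(t,u):\mathcal M\to D\times T$, with $T$ a disk, whose restriction over $u=0$ is $\varphi$. After shrinking, $\mathcal M$ is nonsingular and $u$ is a submersion. Denote the restriction over $u$ by $\varphi_u:M_u\to D$. By Ehresmann's theorem its singular fibers $F_1,F_2,\dots$ satisfy
$$\sum e(F_i)=e(F).\tag{1}$$

The following description of these fibers will be used twice. Let $\tau(u)$ be a critical value of $\varphi_u$. After replacing $u$ by a root, we may assume that $\tau$ is holomorphic and that
$$\operatorname{div}(t-\tau(u))=\sum m_i'\,\mathcal C_i,\tag{2}$$
where for $u\ne0$ the curves $\mathcal C_i\cap M_u$ are the distinct irreducible components of the fiber. (Apply Stein factorization to the normalizations of the components of this divisor.) By properness each $\mathcal C_i$ cuts out on $M$ a nonzero effective divisor supported on $F$. Its canonical degree is nonnegative and equals that of $\mathcal C_i\cap M_u$. Hence $\varphi_u$ is again minimal.

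We say that $F$ *splits* if, for some deformation, $\varphi_u$ has at least two singular fibers for small $u\neq 0$. A singular fiber that does not split is *atomic*. These notions refer to the given complex structure. By (1), finitely many splittings reduce any singular fiber to atomic ones. The *Morsification conjecture* says that every atomic fiber is a Lefschetz fiber or a multiple of a smooth curve.

**Theorem 1.** *Let $F$ be an atomic fiber which is neither a Lefschetz fiber nor a multiple of a smooth curve. Then*

(i) *$R$ has only nodes, and the two branches at each node have different multiplicities in $F$; and*

(ii) *the genera $g_i$ of the components $C_i$ satisfy*
$$\sum_{i=1}^n\bigl(g_i-1-C_i^2\bigr)\le 1+\frac{g-1}{k}.$$

**Corollary 1.1.** *The Morsification conjecture holds in genus three. In genus four the only possible exception is a chain $C_1+2C_2+C_3$ with $g_1=g_3=0$ and $g_2=2$.*

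Splittings were constructed by Moishezon [Mo] for elliptic fibers, by Horikawa [Ho] in genus two, and by Arakawa and Ashikaga [AA] for hyperelliptic families. Takamura [Ta2] showed that for $g\le5$ every fiber other than the two expected kinds is *topologically equivalent* to one that splits. In Theorem 1 and its corollary no such change of complex structure is made. This is essential in §4, since the quantity estimated there is not topological.

Theorem 1 is proved in §§2 and 3. Here we deduce the corollary. Put $r_i=-C_i^2$ and $r=\sum r_i$, let $\nu$ be the number of nodes of $R$, and set $g'=1+(g-1)/k$. Denote by $m,m'$ the multiplicities at a node. The equations $F\cdot C_i=0$ give
$$r=\sum_{\rm nodes}\Bigl(\frac m{m'}+\frac{m'}m\Bigr)=2\nu+\sum_{\rm nodes}\frac{(m-m')^2}{mm'}.\tag{3}$$

*Proof of Corollary 1.1.* Suppose that (i) and (ii) hold and $g\le4$. By minimality each term $g_i-1+r_i$ is at least $\max(1,r_i-1)$. So $2\le n\le4$, and (3) gives $2\nu<r\le n+4$.

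If $n=2$, then $r_1r_2=\nu^2$, $r_1\ne r_2$ and $r_i\le4$. Thus we may take $(r_1,r_2)=(1,4)$ and $F/k=2C_1+C_2$. Adjunction gives $g'=2g_1+g_2+1$. Then (ii) forces $g_1\ge2$ and $g'\ge5$, which is excluded.

If $n\ge3$, then $\nu\le3$. The case $n=\nu=3$ requires the $r_i$ to be $2,2,3$. The intersection matrix is then nonsingular, both for a triangle and for a chain with one double edge, contrary to $F\cdot C_i=0$. So the dual graph is a tree, and its ends have $r_i\ge2$ by (i).

If $n=4$, the ends have $r_i=2$. A star would need $r_i=3/2$ at its center, and a chain would need $(r_2-\frac12)(r_3-\frac12)=1$. Both are impossible. Hence $n=3$ and $r_2=1/r_1+1/r_3$, so that $F/k=C_1+2C_2+C_3$ and $g'=g_1+2g_2+g_3$. Now (ii) says $g_2\ge2$, which leaves only the stated fiber. ∎

## 2. Local moves

We prove part (i) of Theorem 1. The method, which is to deform $\varphi$ near a point and glue, is that of [Mo] and [Ta1].

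Let $\mathbb B$ be a Milnor ball about a singular point of $R$. Let $A\subset R$ be a thin annulus around one of the circles of $R\cap\partial\mathbb B$, lying on a component of multiplicity $m$. Suppose that $\varphi_u$ is a deformation of $\varphi$ on a neighborhood of $\mathbb B$, and that near each such $A$ it has the form $h_u^m\epsilon_u$. Here $\epsilon_u$ is a unit, $h_0$ is a reduced equation of $A$, and both $h_u$ and $\epsilon_u$ are holomorphic in $u$.

Choose a function $z$ near $A$ restricting to a coordinate on $A$, and write $\epsilon_0|A=\epsilon(z)$. Put $w=h_u\,(\epsilon_u/\epsilon(z))^{1/m}$, taking the root close to $1$. In the coordinates $(z,w)$ we have $\varphi_u=w^m\epsilon(z)$, independently of $u$. We can therefore glue along these charts to the trivial deformation of the rest of $M$. The result is a deformation of the whole family.

If $F$ is reduced, every deformation near the critical points has the required form. Unless $F$ is a Lefschetz fiber, the sum of the Milnor numbers is at least two. A generic arc in the product of the versal unfoldings then has at least two critical values, so $F$ splits.

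Suppose that $F$ is not reduced and that (i) fails at a point. Write $\varphi=\prod h_i^{\mu_i}$ there, with the $h_i$ irreducible, and deform as follows.

- If some branch is singular, call it $h_1=0$ and replace $h_1$ by $h_1-u$. The deformed branch has positive genus.
- If all branches are smooth and two are tangent, call them $h_1=0$ and $h_2=0$ and make the same replacement. They now meet in at least two points.
- If there are three or more smooth transverse branches, make the same replacement. Three of them now form a triangle.
- If $\varphi=(h_1h_2)^m$ at a node, take $\varphi_u=(h_1h_2-u)^m$. The node becomes an annulus.

In each case $\varphi_u^{-1}(0)\cap\mathbb B$ is connected and has positive first Betti number, whereas $R\cap\mathbb B$ is contractible. Outside $\mathbb B$ the fiber is topologically unchanged. So the fiber $\varphi_u^{-1}(0)$, which is still not reduced, has smaller $e$ than $F$. By (1) there is another singular fiber. This proves (i).

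## 3. Critical scheme

Assume that $F$ satisfies (i) and violates (ii). We will show that it splits. The idea is to compare the infinitesimal deformations that change the singularities of $\varphi$ with the obstructions to extending them. Both are measured by a sheaf on the critical scheme, and the failure of (ii) says that the former outnumber the latter. The reduction to finitely many equations is Kuranishi's method.

Locally $\varphi=h^k$, where $h$ is determined up to a $k$th root of unity. Thus $h$ is a section of a flat line bundle $\eta$, and the $k$th power of any section of $\eta$ is a function. Vector fields act on sections of $\eta$. Define
$$\mathcal Q=\operatorname{coker}\bigl(T_M\to\eta,\ \ \xi\mapsto\xi h\bigr).$$
This sheaf is supported on $F$.

At a node we have coordinates with $h=x^py^q$, and the image of $T_M$ is $x^{p-1}y^{q-1}(x,y)$. At other points of $R$ we have $h=x^p$, and the image is $(x^{p-1})$. So $\mathcal Q$ maps onto $\eta|Z$, where $Z=F/k-R$, with kernel of length $\nu$. Let $K$ be the canonical class of $M$. The bundle $\eta$ is numerically trivial, and
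$$Z^2=R^2=2\nu-r,\qquad K\cdot Z=2g'-2-\sum(2g_i-2+r_i).$$
By the Riemann–Roch theorem and our assumption,
$$\chi(\mathcal Q)=\nu-\tfrac12Z\cdot(Z+K)=\sum(g_i-1+r_i)-g'+1\ \ge\ 2.\tag{4}$$

**A formal deformation.** Cover $R$ by two affine open subsets. A Stein subvariety has a Stein neighborhood [S], so there are Stein open sets $U_1,U_2\subset M$ covering $R$. Put $U=U_1\cap U_2$ and
$$V_0=\Gamma(U_1,\eta)\oplus\Gamma(U_2,\eta)\oplus\Gamma(U,T_M),\qquad V_1=\Gamma(U,\eta).$$
Consider the formal map from $V_0$ to $V_1$ given by
$$E(\alpha_1,\alpha_2,\xi)=(h+\alpha_1)-e^{\xi}(h+\alpha_2).$$
Write $E=L+E'$, where $L=\alpha_1-\alpha_2-\xi h$ and $E'$ consists of the terms of degree at least two. By Cartan's Theorem B, $\operatorname{coker}L=H^1(\mathcal Q)$. For the same reason, reducing $\alpha_1,\alpha_2$ modulo the image of $T_M$ gives a surjection $\ker L\to H^0(\mathcal Q)$.

Choose $W\subset\ker L$ mapping isomorphically onto a hyperplane of $H^0(\mathcal Q)$. If $k=1$, take this hyperplane complementary to the constants. Choose a linear projection $P$ of $V_1$ onto $\operatorname{im}L$ and a linear right inverse $S:\operatorname{im}L\to V_0$ of $L$. The equation
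$$X(w)=w-SPE'(X(w))$$
determines, degree by degree, a formal power series $X$ on $W$ with coefficients in $V_0$. It satisfies $E(X(w))=(1-P)E'(X(w))$.

Thus $E(X(w))=0$ is a system of $h^1(\mathcal Q)$ formal equations without constant term in $h^0(\mathcal Q)-1$ unknowns. By (4) and Krull's theorem its solution space has positive dimension, and hence contains a formal arc $w(u)=u^jw_j+\cdots$ with $j\ge1$ and $w_j\ne0$. Write
$$X(w(u))=(\alpha_1,\alpha_2,\xi)=u^jw_j+\cdots.$$
The automorphism $e^\xi$ glues the two hypersurfaces $t=(h+\alpha_i)^k$ to a flat formal deformation of the complex space $F$ over $\mathbb C[[t,u]]$. Modulo $u^j$ it is the trivial deformation of $\varphi$.

Any deformation trivialized modulo $u^j$ has a *leading class*, defined as follows. At a point $p\in F$, identify the completed local ring of the total space with $\widehat{\mathcal O}_{M,p}[[u]]$, compatibly with the trivialization. Then
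$$t=\varphi+u^j\theta_p+\cdots.\tag{5}$$
Another identification changes $\theta_p$ by an element of the Jacobian ideal $J$ of $\varphi$. The leading class is the collection $\theta=(\theta_p\bmod J)$. We call it *constant* if a single complex number represents it at all points.

For our deformation, $\theta=kh^{k-1}\bar w_j$, where $\bar w_j\ne0$ is the image of $w_j$ in $H^0(\mathcal Q)$. This class is not constant. For $k=1$ that follows from the choice of $W$. For $k>1$, multiplication by $h^{k-1}$ embeds $\mathcal Q$ in $\mathcal O_M/J$ as a nilpotent ideal, and a nonzero nilpotent section is not constant.

**Convergence.** The compact complex space $F$ has a convergent versal deformation [D, G], with base $(V,0)\subset(\mathbb C^N,0)$. The family $\varphi$ is induced by a convergent arc $v_0(t)$ in $V$. By versality our formal deformation, together with its trivialization, is induced by a formal map to $V$ of the form
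$$v_0(t)+u^j\psi(t,u).$$
Artin's approximation theorem [Ar] provides a convergent $\tilde\psi$, with $\tilde\psi(0,0)=\psi(0,0)$, such that $v_0+u^j\tilde\psi$ also satisfies the equations of $V$. This map induces a holomorphic deformation $\Phi$ of $\varphi$, trivialized modulo $u^j$.

The leading class has not changed. It suffices to check this at a singular point $p$ of the complex space $F$. There the versal family is a hypersurface $G(x,y,v)=0$. Since $M$ is nonsingular, $G_v\cdot v_0'\ne0$ at $p$, and $x,y$ are coordinates on $M$. Implicit differentiation gives
$$\theta_p=-\frac{G_v\cdot\psi(t,0)}{G_v\cdot v_0'(t)}\,\Big|_{\,v=v_0(t),\ t=\varphi}.$$
Replacing $\psi$ by $\tilde\psi$ changes this by a multiple of $\varphi$. Since $\varphi$ is locally a monomial, it belongs to $J$.

**Splitting.** Suppose that $\Phi$ does not split $F$. Then $\varphi_u$ has exactly one singular fiber, over $\tau(u)$, and its monodromy is that of $F$. Matsumoto and Montesinos proved that minimal degenerating families of genus $g\ge2$ with conjugate monodromies are topologically equivalent [MM1, Theorem 1; MM2]. So this fiber has $n$ components, with multiplicities $m_1,\dots,m_n$.

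Pass to a root of $u$ as in (2). This multiplies $j$ by an integer and preserves $\theta$. Restricting (2) to $M$ gives
$$F=\sum_{i=1}^n m_i\,(\mathcal C_i|M).$$
The coefficients of $F$ add up to $\sum m_i$, so each $\mathcal C_i|M$ is a single reduced component. All $n$ components must occur, so these are distinct.

It follows that at each point of $F$ the equations of the $\mathcal C_i$ through that point, together with $u$, are part of a coordinate system on $\mathcal M$. Absorbing a unit, we get $t-\tau(u)=x^my^{m'}$ with $m'\ge0$. Hence there is a local vector field $\Xi$ with $\Xi u=1$ and $\Xi t=\tau'(u)$.

In the product coordinates used in (5), write $\Xi=\partial_u+\sum u^i\xi_i$ and $\tau=\sum\tau_iu^i$. The coefficient of $u^{j-1}$ in $\Xi t=\tau'$ reads
$$j\,\theta_p+\xi_{j-1}\varphi=j\,\tau_j.$$
So $\theta$ is the constant $\tau_j$, a contradiction. Therefore $F$ splits, and Theorem 1 is proved. ∎

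## 4. Horikawa index

Let $\lambda$ be the Hodge class and $\delta=\sum\delta_i$ the boundary class on the moduli stack $\overline{\mathcal M}_g$ of stable curves. By a *modular form of type $(a,b)$*, where $a$ and $b$ are positive integers, we mean a nonzero section $s$ of the line bundle $a\lambda-b\delta$. Its *slope* is $a/b$. An effective divisor of class $a\lambda-\sum b_i\delta_i$ with all $b_i\ge b$ defines such a form.

Call a family *$s$-general* if $s$ does not vanish at all of its smooth fibers. For a degenerating family, $s$ gives a section of $(\det\varphi_*\omega_{M/D})^{\otimes a}$ over $D-\{0\}$. This line bundle is defined on all of $D$ by the given surface $M$, with no base change.

**Theorem 2.** *Let $s$ be a modular form of type $(a,b)$ with $a\ge6b$. For every $s$-general minimal degenerating family, $s$ extends holomorphically over the origin, and its order of vanishing there satisfies*
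$$\operatorname{ord}_F s\ \ge\ b\,e(F).$$

We first treat the atomic fibers. The computation of the colength below is a form of Tan's formula for the effect of base change [T].

**Lemma.** *Let $s$ be a modular form of any type $(a,b)$. If the central fiber $F$ of an $s$-general family is atomic and is not a Lefschetz fiber, then $s$ extends holomorphically and $\operatorname{ord}_Fs\ge a\,e(F)/6$.*

*Proof.* By Theorem 1, $R$ has normal crossings and smooth components. Put $e=e(F)$, $\omega=\omega_{M/D}$ and
$$\gamma=\sum(g_i-1),\qquad \beta=\sum_{\rm nodes}\frac{\gcd(m,m')^2}{mm'}.$$
Then
$$e=2g-2-2\gamma-\nu,\qquad K\cdot(F-R)=e+\nu-r.\tag{6}$$

Let $d$ be a common multiple of the $m_i$. Make the base change $t=\tilde t^{\,d}$ and normalize, obtaining $\pi:Y\to M$ and $\tilde\varphi:Y\to\tilde D$. The central fiber of $Y$ is reduced and nodal [BHPV, III.10]. In monomial coordinates one sees that
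$$\omega_{Y/\tilde D}=\pi^*\omega(R-F),\qquad \pi_*\mathcal O_Y=\bigoplus_{i=0}^{d-1}\tilde t^{\,i}\,\mathcal O_M(\lfloor iF/d\rfloor).$$
Consequently
$$\pi_*\omega_{Y/\tilde D}=\bigoplus_{i=0}^{d-1}\tilde t^{\,i}\,\omega(-Z_i),\qquad Z_i=F-R-\lfloor iF/d\rfloor=\lfloor (d-1-i)F/d\rfloor.$$

Thus $\tilde\varphi_*\omega_{Y/\tilde D}$ is a subsheaf of the pullback of $\varphi_*\omega$, of some finite colength $c$. It is also the Hodge bundle of the stable model, with respect to which $s$ is holomorphic. Hence $s$ extends, and
$$\operatorname{ord}_Fs\ge ac/d.$$

The sheaf $R^1\tilde\varphi_*\omega_{Y/\tilde D}$ is free, so its summands $R^1\varphi_*\omega(-Z_i)$ are torsion free. Therefore $\varphi_*\omega\to H^0(\omega|Z_i)$ is surjective, and
$$c=\sum h^0(\omega|Z_i)\ \ge\ \sum\chi(\omega|Z_i)=\frac d2\int_0^1\bigl(K\cdot\lfloor xF\rfloor-\lfloor xF\rfloor^2\bigr)\,dx.$$
The mean of $\lfloor xF\rfloor$ is $(F-R)/2$. With braces denoting fractional parts, we have $\lfloor xF\rfloor^2=\{xF\}^2$. The classical identity
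$$\int_0^1\{mx\}\{m'x\}\,dx=\frac14+\frac{\gcd(m,m')^2}{12mm'}$$
shows that the mean of this square is $-r/3+\nu/2+\beta/6$. With (6) we obtain
$$\frac cd\ \ge\ \frac e4-\frac{r+\beta}{12}.$$

It remains to see that $e\ge r+\beta$. For a multiple of a smooth curve, $r=\beta=0$. Otherwise Theorem 1 applies. Part (ii) gives $\gamma+r\le g$, so $e\ge2r-\nu-2$ by (6). Part (i) gives $|m-m'|\ge\gcd(m,m')$ at every node, so $r\ge2\nu+\beta$ by (3). Hence
$$e\ge r+\beta+\nu-2.$$
Finally $\nu\ge2$, because in a fiber with two components meeting once the two multiplicities are equal. ∎

*Proof of Theorem 2.* We use induction on $e(F)$. The assertion is clear for a smooth fiber. A Lefschetz fiber is stable and meets $\delta$ with multiplicity one, so the assertion holds there by the definition of $s$. The Lemma covers all other atomic fibers, since $a/6\ge b$.

Suppose that a deformation $\Phi$ splits $F$. All its fibers have $h^0(\mathcal O)=1$ [BHPV, III.11]. So $\Phi_*\omega_{\mathcal M/D\times T}$ is locally free and commutes with base change. After trivializing its determinant, $s$ becomes a holomorphic function $s(t,u)$ off the critical values.

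Choose $\rho$ such that $s(t,0)\ne0$ for $0<|t|\le\rho$. For small $u\neq0$, the induction hypothesis shows that $s(\cdot,u)$ is holomorphic on $|t|\le\rho$. The Cauchy integral over $|t|=\rho$ therefore extends $s$ holomorphically in both variables, including at $u=0$. By the argument principle, the induction hypothesis and (1),
$$\operatorname{ord}_Fs\ \ge\ \sum\operatorname{ord}_{F_i}s\ \ge\ b\sum e(F_i)=b\,e(F).\qquad∎$$

Define the *Horikawa index* of a fiber, smooth or singular, by
$$H(F)=\frac1b\operatorname{ord}_Fs-e(F).$$
We have just seen that it is nonnegative and that its total is conserved under deformation.

Now let $f:X\to B$ be a relatively minimal fibration of genus $g$ over a compact curve. Put $\chi_f=\deg f_*\omega_{X/B}$, $K_f^2=\omega_{X/B}^2$ and $e_f=\sum e(F)$. Noether's formula reads $12\chi_f=K_f^2+e_f$, and the signature of $X$ is $4\chi_f-e_f$. If $f$ is $s$-general, then $s$ has $a\chi_f$ zeros on $B$. This gives the following.

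**Corollary 2.1.** *If $a\ge 6b$ and $f$ is $s$-general, then*
$$K_f^2=\Bigl(12-\frac ab\Bigr)\chi_f+\sum_FH(F),\qquad \operatorname{Sign}X=\sum_F\Bigl(\frac{4b}aH(F)-\Bigl(1-\frac{4b}a\Bigr)e(F)\Bigr),$$
*and $H(F)\ge0$ for every fiber.*

When $a>6b$, the Lemma shows that every atomic fiber other than a Lefschetz fiber has $H>0$. So a fiber with $H(F)=0$ splits into Lefschetz fibers in finitely many steps, in any genus.

Eisenbud and Harris [EH] found effective divisors of the following two kinds. If $g+1$ is composite, there is one supported on the closure of the Brill–Noether special curves, with $a/b_0=6+12/(g+1)$. If $g=2\ell-2\ge4$, there is one supported on the closure of the curves failing the Petri condition, with $a/b_0=(6\ell^2+\ell-6)/(\ell^2-\ell)$. In both cases $b_i\ge b_0$ for all $i$.

**Corollary 2.2.** *Let $f$ be relatively minimal, with arbitrary singular fibers. If $g+1$ is composite and some smooth fiber is Brill–Noether general, then*
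$$K_f^2\ \ge\ \frac{6(g-1)}{g+1}\,\chi_f.$$
*If $g\ge4$ is even and some smooth fiber satisfies the Petri condition, then*
$$K_f^2\ \ge\ \frac{2(g-1)(3g+2)}{g(g+2)}\,\chi_f.$$

For comparison, the bound valid for all fibrations is $K_f^2\ge(4-4/g)\chi_f$ [X]. Konno [K] proved the first inequality of Corollary 2.2 for odd $g$ by means of syzygies, and the case $g=4$ of the second is due to Z. Chen and Konno (see [AK]). Ashikaga and Yoshikawa [AY] used divisors on the moduli space to localize the signature. The closest work is that of Enokizono [En], who derived slope equalities from such divisors for fibrations whose fibers satisfy the Morsification conjecture. Conserving the index under splitting is the idea of [R] and [En]. What is added here is Theorem 1, which controls the fibers that remain.

The bounds for $g=6$ and $g=8$ are attained. A general pencil in $|-2K|$ on the quintic del Pezzo surface has $g=6$ and $(K_f^2,\chi_f)=(25,6)$. A general pencil of hyperplane sections of a general K3 surface of degree $14$ has $g=8$ and $(K_f^2,\chi_f)=(42,9)$.

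The result can also be stated without naming a divisor. Say that an inequality holds for *general* fibrations of a given kind if it holds whenever some smooth fiber lies outside a fixed countable union of proper subvarieties of the moduli space.

**Corollary 2.3.** *Let $c\le6$ be rational. If $K_f^2\ge c\chi_f$ holds for general semistable fibrations of genus $g$, then it holds for general relatively minimal fibrations of genus $g$.*

*Proof.* A complete curve through a very general point of the moduli space carries a semistable fibration after a finite covering. The hypothesis therefore says that $(12-c)\lambda-\delta$ is nonnegative on all covering families of curves. By the duality theorem of [BDPP], applied on a resolution, this class is pseudoeffective. Since $\lambda$ is big, there is a modular form of slope $12-c+1/N$ for every positive integer $N$. Apply Corollary 2.1 to these forms and let $N\to\infty$. ∎

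Only the total boundary class $\delta$ appears in Theorem 2. The following example shows that for $g\ge3$ the class $\delta_1$ does not extend to an invariant of fibers conserved under splitting.

Let $C$ be an elliptic curve, let $\mathcal L$ be a line bundle of degree one on it, and let $\sigma$ be a nonzero section. Choose a section $q$ of $\mathcal L^2$ with distinct zeros $p_1,p_2$. In the total space of $\mathcal L$ consider the curves of genus two
$$z^2=tq+u^2\sigma^2.$$
For $u\ne0$ this family has four Lefschetz fibers. Three are irreducible. The fourth, over $t=0$, has the two components $z=\pm u\sigma$. The threefold has two nodes, lying over $p_1$ and $p_2$. Any small resolution gives the same minimal family at $u=0$, with central fiber $A_1+2C+A_2$ and $A_1,A_2$ rational.

Through the node over $p_i$ pass the two sections $z=\pm u\sigma(p_i)$. They lie in different rulings, so either prescribed one lifts to a section of a suitable small resolution. Choose a sign at each node and remove disk neighborhoods of the two lifted sections. In their place glue a product family whose fiber is connected, of genus $g-3$, with two boundary circles. Use gluing coordinates which at $u=0$ do not depend on the signs.

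We obtain deformations of one and the same degenerating family of genus $g$. Equal signs split its fiber into three irreducible Lefschetz fibers and one with an elliptic tail. Opposite signs split it into four irreducible Lefschetz fibers. The genus two splitting used here is Matsumoto's [Ma], and its different systems of sections were studied topologically by Hamada [Ha].
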